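# Holomorphic forms on coverings and the Sarnak–Xue conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Sarnak–Xue conjecture for the holomorphic and antiholomorphic cohomological representations of $SU(n,1)$, for cocompact arithmetic lattices of every type and all principal levels. More generally, we show that $h^{p,0}=O(\mathrm{vol}^{p/n})$ on the principal congruence coverings of a compact arithmetic quotient of an irreducible bounded symmetric domain of dimension $n$. The proof uses the complex Monge–Ampère equation and no trace formula. It also gives bounds for Galois coverings of general compact Kähler manifolds.

## 1. Introduction

All manifolds are connected. For a function $f$ on a compact Kähler manifold $(X,\omega)$ of dimension $n$, we write
$$\mathbb E(f)=\int_X f\,\omega^n\Big/\int_X\omega^n .$$
The degree $p$ always satisfies $1\le p\le n$.

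**Setting 1.1.** Let $\Bbbk$ be a totally real number field with ring of integers $\mathcal O$. Let $\mathbf G\subset GL_\ell$ be a simply connected, absolutely almost simple, anisotropic group over $\Bbbk$. Assume that its group of points at one real place is a noncompact group $G$ of Hermitian type, and that it is compact at the other real places. Let $\mathcal D=G/K$ be the bounded symmetric domain, with base point $o$ and complex dimension $n$.

Fix a subgroup $\Gamma$ of finite index in $\mathbf G(\Bbbk)\cap GL_\ell(\mathcal O)$. It is a cocompact lattice in $G$. For a nonzero ideal $\mathfrak n\subset\mathcal O$, put
$$\Gamma(\mathfrak n)=\{\gamma\in\Gamma:\gamma\equiv1\bmod\mathfrak n\},\qquad X(\mathfrak n)=\Gamma(\mathfrak n)\backslash\mathcal D,\qquad V(\mathfrak n)=[\Gamma:\Gamma(\mathfrak n)].$$
We discard the finitely many $\mathfrak n$ for which $\Gamma(\mathfrak n)$ has torsion. Then $X(\mathfrak n)$ is a compact Kähler manifold whose volume is proportional to $V(\mathfrak n)$.

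For an irreducible unitary representation $\pi$ of $G$, let $m(\pi,\mathfrak n)$ be its multiplicity in $L^2(\Gamma(\mathfrak n)\backslash G)$. Let $s(\pi)$ be the infimum of the numbers $s\ge2$ such that the $K$-finite matrix coefficients of $\pi$ lie in $L^s(G)$. Sarnak and Xue proposed the following bound, for semisimple groups in general.

**Conjecture 1.2** ([SX]). *For every $\varepsilon>0$, one has $m(\pi,\mathfrak n)=O\big(V(\mathfrak n)^{2/s(\pi)+\varepsilon}\big)$.*

For $G=SU(n,1)$, the conjecture predicts that the Betti number $b_j(X(\mathfrak n))$ is $O(V(\mathfrak n)^{j/n+\varepsilon})$ when $j\le n$.

Sarnak and Xue proved their conjecture for $SL_2(\mathbb R)$ and $SL_2(\mathbb C)$. For $b_1$ in the case of $SU(2,1)$, they obtained the exponent $7/12$. Geometric methods, such as those of Yeung [Ye] and Di Cerbo–Stern [DS], give power savings in all dimensions but do not reach the predicted exponent.

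The strongest results come from endoscopy. Marshall [M] obtained the exponent $3/8$ for $b_1$ when $n=2$. Marshall–Shin [MS] and Dalal–Gerbelli-Gauthier [DG] obtained the predicted bound, and sharper ones, for cohomological representations of unitary groups attached to Hermitian forms. These two papers restrict the level to primes that split in the CM extension, and they take the endoscopic classification for inner forms as an input.

We prove the conjecture for all representations that contribute holomorphic forms, without these restrictions. The analytic tool is the following inequality. The trace and the capacity in its statement are pointwise invariants, defined in Section 2.

**Theorem 1.3** (= Theorem 3.1). *Every smooth closed semipositive $(p,p)$-form $\Omega$ on a compact Kähler manifold of dimension $n$ satisfies*
$$\mathbb E\big((\operatorname{cap}\Omega)^{n/p}\big)^{p/n}\le\mathbb E(\operatorname{tr}\Omega).$$

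Its proof combines Yau's theorem [Y] with a pointwise inequality. This method goes back to Demailly's mass concentration [D] and to the arguments of Chiose [Ch] and Popovici [P]. The statement is a complex counterpart of D. Serre's inequality for divergence-free positive tensors [S]. It is also related to Xiao's Bézout-type inequalities [X].

Theorem 1.3 prevents holomorphic forms from concentrating on a small part of a large manifold, unless their values are degenerate there. This gives a bound for arbitrary Galois coverings.

**Theorem 1.4** (= Corollary 4.2). *Let $X$ be a compact Kähler manifold of dimension $n$, and let $1\le k\le n/p$. Assume that $\Omega^k\not\equiv0$ for every nonzero smooth closed semipositive $(p,p)$-form $\Omega$ on $X$. (This holds if $h^{p,p}(X)=1$.) Then there is a constant $C$ such that*
$$h^{p,0}(X')\le C\,d^{1/k}$$
*for every étale Galois covering $X'\to X$ of finite degree $d$.*

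For congruence coverings, degeneracy can be removed by rotating a form with finitely many Hecke translates. Such translates were used by Oda [O] and Clozel [Cl] to prove nonvanishing of restrictions and cup products. We obtain a sup-norm bound and a dimension bound.

**Theorem 1.5** (a special case of Theorem 5.1). *In Setting 1.1 there is a constant $C$ with the following property. For every $\mathfrak n$, every unitary flat bundle $\mathcal E$ on $X(\mathfrak n)$, and every $u\in H^0(X(\mathfrak n),\Omega^p_{X(\mathfrak n)}\otimes\mathcal E)$,*
$$\sup|u|^2\le C\,V(\mathfrak n)^{p/n}\,\mathbb E(|u|^2).$$
*Moreover,*
$$h^0(X(\mathfrak n),\Omega^p_{X(\mathfrak n)}\otimes\mathcal E)\le C\operatorname{rank}(\mathcal E)\,V(\mathfrak n)^{p/n}.$$

This applies to all irreducible domains, including the two exceptional ones. For the ball, $p/n$ is the exponent of Conjecture 1.2.

**Theorem 1.6** (= Corollary 5.3). *Let $G=SU(n,1)$. Let $\pi$ be an irreducible unitary representation such that $H^{p,0}(\mathfrak g,K;\pi\otimes F)$ or $H^{0,p}(\mathfrak g,K;\pi\otimes F)$ is nonzero for some irreducible finite-dimensional representation $F$. Then*
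$$m(\pi,\mathfrak n)=O\big(V(\mathfrak n)^{2/s(\pi)}\big).$$

To our knowledge, Theorem 1.6 is new for $n\ge3$ in this generality. It settles only part of Conjecture 1.2, since we treat neither representations of Hodge type $(a,b)$ with $ab\ne0$ nor non-cohomological representations. For domains of higher rank, we do not claim that $p/n$ is the conjectured exponent. Where [M], [MS] and [DG] apply, their exponents can be smaller than ours.

Section 2 contains linear algebra and a lemma on congruence subgroups. Theorem 1.3 is proved in Section 3 and applied to Galois coverings in Section 4. Section 5 proves Theorems 1.5 and 1.6.

## 2. Preliminaries

Let $W$ be the space of $(1,0)$-covectors at a point of an $n$-dimensional Hermitian manifold $(X,\omega)$.

**Definition 2.1** (Semipositivity, trace and capacity). A $(p,p)$-form $\Omega$ is *semipositive* at the point if
$$\Omega=i^{p^2}\sum_a\xi_a\wedge\overline{\xi_a}\qquad\text{with }\xi_a\in\Lambda^pW.$$
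Equivalently, its coefficient matrix is positive semidefinite. For a positive definite $(1,1)$-form $\tau$, put $\operatorname{tr}_\tau\Omega=\Omega\wedge\tau^{n-p}/\tau^n$. We define
$$\operatorname{tr}\Omega=\operatorname{tr}_\omega\Omega,\qquad \operatorname{cap}\Omega=\inf\{\operatorname{tr}_\tau\Omega:\ \tau>0,\ \tau^n=\omega^n\}.$$

Sums and wedge products of semipositive forms are semipositive. Adding a semipositive form does not decrease the capacity. By rescaling, every $\tau>0$ satisfies
$$\Omega\wedge\tau^{n-p}\ge(\operatorname{cap}\Omega)\,(\tau^n/\omega^n)^{(n-p)/n}\,\omega^n. \tag{2.1}$$

We normalize the Hermitian norm on $\Lambda^pW$ by $|\xi|^2=\operatorname{tr}(i^{p^2}\xi\wedge\bar\xi)$. The group $SL(W)$ acts transitively on the metrics with a given volume form, so
$$\operatorname{cap}\Omega=\inf_{g\in SL(W)}\sum_a|g\xi_a|^2. \tag{2.2}$$

**Lemma 2.2.** *Let $\mathcal K$ be a compact set of semipositive forms at a point, all of positive capacity. There are $\eta,c>0$ such that every semipositive form within distance $\eta$ of $\mathcal K$ has capacity at least $c$.*

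*Proof.* By compactness it suffices to work near a single $\Omega_0\in\mathcal K$. Put $N=\binom np$. The columns of the positive square root of the coefficient matrix of $\Omega$ give a tuple $\xi(\Omega)\in(\Lambda^pW)^N$. This tuple represents $\Omega$ and depends continuously on it.

By (2.2), the closure of the $SL(W)$-orbit of $\xi(\Omega_0)$ does not contain $0$. The Euclidean and Zariski closures of an orbit coincide. Invariant polynomials of a reductive group separate disjoint closed invariant subvarieties [MFK, Chapter 1, §2]. Hence there is an invariant homogeneous polynomial $f$ of degree $e>0$ with $f(\xi(\Omega_0))\ne0$.

Normalize $f$ so that $|f(\xi)|\le|\xi|^e$ for all $\xi$. Invariance and (2.2) give
$$\operatorname{cap}\Omega\ge|f(\xi(\Omega))|^{2/e}.$$
The right-hand side is continuous in $\Omega$ and positive at $\Omega_0$. ∎

**Lemma 2.3.** *Let $H\subset U(W)$ be a compact group acting irreducibly on $W$. There are $\kappa_1,\dots,\kappa_m\in H$ and $c>0$ such that every semipositive $(p,p)$-form $\Omega$ satisfies*
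$$\operatorname{cap}\Big(\sum_j\kappa_j\Omega\Big)\ge c\operatorname{tr}\Omega.$$

*Proof.* Let $g\in SL(W)$, and write $g^*g=e^A$ with $A$ Hermitian and traceless. Denote by $A_p$ the derivation of $\Lambda^pW$ induced by $A$. For a unit vector $\xi\in\Lambda^pW$, Jensen's inequality gives
$$\int_H|g\kappa\xi|^2\,d\kappa=\int_H\langle e^{A_p}\kappa\xi,\kappa\xi\rangle\,d\kappa\ \ge\ \exp\int_H\langle A_p\kappa\xi,\kappa\xi\rangle\,d\kappa,$$
where $d\kappa$ is the Haar probability measure. By Schur's lemma, $\int_H\kappa^{-1}A\kappa\,d\kappa$ is scalar. It is traceless, so it is zero. Thus the right-hand side equals $1$.

Choose $\kappa_1,\dots,\kappa_m\in H$ whose images in $\operatorname{End}(\Lambda^pW)$ form a basis of the linear span of $H$. Every $\kappa\in H$ acts as a linear combination of them with uniformly bounded coefficients. Therefore, for all $\xi$ and $g$,
$$|\xi|^2\le\int_H|g\kappa\xi|^2\,d\kappa\le C\sum_j|g\kappa_j\xi|^2,$$
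with $C$ independent of $\xi$ and $g$. Sum over the $\xi_a$ that represent $\Omega$, and apply (2.2). ∎

**Lemma 2.4.** *In Setting 1.1, the group $\mathbf G(\Bbbk)$ is dense in $G$. For each $\gamma\in\mathbf G(\Bbbk)$, the index*
$$[\Gamma(\mathfrak n):\Gamma(\mathfrak n)\cap\gamma^{-1}\Gamma(\mathfrak n)\gamma]$$
*is bounded independently of $\mathfrak n$.*

*Proof.* Density is the real approximation theorem for connected groups [PR, Theorem 7.7].

The subgroup $\Gamma_1=\Gamma\cap\gamma^{-1}\Gamma\gamma$ has finite index in $\Gamma$. Choose a positive integer $M$ such that $M\gamma$ and $M\gamma^{-1}$ have entries in $\mathcal O$. If $\delta\in\Gamma_1\cap\Gamma(M^2\mathfrak n)$, then
$$\gamma\delta\gamma^{-1}=1+\gamma(\delta-1)\gamma^{-1}\in\Gamma(\mathfrak n).$$
So the index is at most $[\Gamma:\Gamma_1]\,[\Gamma(\mathfrak n):\Gamma(M^2\mathfrak n)]$. Reduction modulo $M^2\mathfrak n$ bounds the second factor by
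$$\#(\mathfrak n/M^2\mathfrak n)^{\ell^2}=M^{2\ell^2[\Bbbk:\mathbb Q]}.\qquad∎$$

We will also use Cauchy's estimates for holomorphic maps with values in a Hermitian vector space. Their constants do not depend on the dimension of that space.

## 3. An inequality for closed semipositive forms

We use Yau's theorem [Y] in the following form. On a compact Kähler manifold $(X,\omega)$, every smooth positive volume form of total mass $\int_X\omega^n$ equals $\tau^n$ for a Kähler form $\tau$ cohomologous to $\omega$.

**Theorem 3.1.** *Let $\Omega$ be a smooth closed semipositive $(p,p)$-form on a compact Kähler manifold $(X,\omega)$ of dimension $n$. Then*
$$\mathbb E\big((\operatorname{cap}\Omega)^{n/p}\big)^{p/n}\le\mathbb E(\operatorname{tr}\Omega).$$

*Proof.* The function $\operatorname{cap}\Omega$ is upper semicontinuous and lies between $0$ and $\operatorname{tr}\Omega$. This proves the case $p=n$.

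Suppose $p<n$. Let $f>0$ be a smooth function with $\mathbb E(f^{n/(n-p)})=1$. Choose a Kähler form $\tau$ cohomologous to $\omega$ with $\tau^n=f^{n/(n-p)}\omega^n$. By (2.1) and Stokes' theorem,
$$\int_X(\operatorname{cap}\Omega)f\,\omega^n\le\int_X\Omega\wedge\tau^{n-p}=\int_X\Omega\wedge\omega^{n-p}.$$
That is, $\mathbb E(f\operatorname{cap}\Omega)\le\mathbb E(\operatorname{tr}\Omega)$. Such functions $f$ are dense in the nonnegative part of the unit sphere of $L^{n/(n-p)}$. Duality with $L^{n/p}$ finishes the proof. ∎

**Corollary 3.2.** *In the situation of Theorem 3.1, let $1\le k\le n/p$. Then*
$$\mathbb E\big(\operatorname{tr}(\Omega^k)\big)\le C_n\,\mathbb E(\operatorname{tr}\Omega)^k,$$
*where $C_n$ depends only on $n$.*

*Proof.* Equip $Y=X\times\mathbb P^{(k-1)n}$ with $\hat\omega=\omega+\omega_{FS}$, so that $\dim Y=kn$. The $(n,n)$-form $\hat\Omega=\Omega\wedge\hat\omega^{n-p}$ on $Y$ is closed and semipositive.

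The trace bounds all coefficients of a semipositive form in a unitary frame. Hence $\hat\Omega^k/\tau^{kn}\le C_n(\operatorname{tr}_\tau\hat\Omega)^k$ for every $\tau>0$. Taking the infimum over $\tau$ with $\tau^{kn}=\hat\omega^{kn}$ gives
$$\hat\Omega^k/\hat\omega^{kn}\le C_n(\operatorname{cap}\hat\Omega)^k.$$
Theorem 3.1 on $Y$ now yields $\mathbb E(\hat\Omega^k/\hat\omega^{kn})\le C_n\,\mathbb E(\operatorname{tr}\hat\Omega)^k$.

By the binomial formula, $\hat\Omega^k/\hat\omega^{kn}$ and $\operatorname{tr}\hat\Omega$ are positive constant multiples of $\operatorname{tr}(\Omega^k)$ and $\operatorname{tr}\Omega$, respectively. The constants depend only on $n$, $p$ and $k$. ∎

## 4. Proof of the results on Galois coverings

Let $(X,\omega)$ be a compact Kähler manifold of dimension $n$, and let $X'\to X$ be a finite étale Galois covering with the pulled-back metric. Choose a basis $(u_a)$ of $H^0(X',\Omega^p_{X'})$ that is orthonormal for the norm $\mathbb E(|u|^2)^{1/2}$, and put
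$$B(X')=i^{p^2}\sum_a u_a\wedge\overline{u_a}.$$
This form is closed, because holomorphic forms on a compact Kähler manifold are closed. It does not depend on the basis. It is therefore invariant under the Galois group, and we regard it as a form on $X$. Its mean trace is $h^{p,0}(X')$.

**Theorem 4.1.** *Let $X_\nu\to X$ be a sequence of étale Galois coverings of finite degrees $d_\nu$, with $h_\nu:=h^{p,0}(X_\nu)>0$. Along a subsequence, $B(X_\nu)/h_\nu$ converges smoothly to a nonzero closed semipositive form $\Omega$ on $X$. Along any such subsequence:*

1. *if $\operatorname{cap}\Omega\not\equiv0$, then $h_\nu=O(d_\nu^{p/n})$;*
2. *if $\Omega^k\not\equiv0$, then $h_\nu=O(d_\nu^{1/k})$.*

*Proof.* Regard $U_\nu=h_\nu^{-1/2}(u_a)_a$ as a holomorphic $p$-form on $X_\nu$ with values in $\mathbb C^{h_\nu}$. The function $|U_\nu|^2$ descends to $X$ and has mean $1$. Applying the mean value inequality on lifts of fixed coordinate balls of $X$, we see that it is uniformly bounded. By Cauchy's estimates, each derivative of $U_\nu$ is uniformly bounded too. This gives the convergent subsequence. The limit has mean trace $1$, so it is nonzero.

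Fix $x\in X$ and a point $x_\nu\in X_\nu$ above it. Put $N=\binom np$. Evaluation at $x_\nu$ has rank at most $N$, so we may choose the orthonormal basis with $u_a(x_\nu)=0$ for $a>N$. Consider the closed semipositive form
$$\Theta_\nu=h_\nu^{-1}\,i^{p^2}\sum_{a\le\min(N,h_\nu)}u_a\wedge\overline{u_a}$$
on $X_\nu$. It satisfies
$$\Theta_\nu(x_\nu)\to\Omega(x),\qquad \mathbb E(\operatorname{tr}\Theta_\nu)\le N/h_\nu.$$
It is built from components of $U_\nu$, so its first derivatives are uniformly bounded.

For (1), choose $x$ with $\operatorname{cap}\Omega(x)>0$, and apply Lemma 2.2 in a local unitary frame. For large $\nu$, we get $\operatorname{cap}\Theta_\nu\ge c>0$ on an embedded ball of fixed radius about $x_\nu$. Since $\operatorname{vol}X_\nu=d_\nu\operatorname{vol}X$, Theorem 3.1 gives $c'd_\nu^{-p/n}\le N/h_\nu$.

For (2), choose $x$ with $\Omega^k(x)\ne0$. For large $\nu$, we have $\operatorname{tr}(\Theta_\nu^k)\ge c>0$ on such a ball. Corollary 3.2 gives $c'd_\nu^{-1}\le(N/h_\nu)^k$. ∎

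**Corollary 4.2.** *Let $1\le k\le n/p$. Assume that $\Omega^k\not\equiv0$ for every nonzero smooth closed semipositive $(p,p)$-form $\Omega$ on $X$. Then $h^{p,0}(X')\le Cd^{1/k}$ for all étale Galois coverings $X'\to X$ of finite degree $d$, with $C$ independent of the covering. The assumption holds if $h^{p,p}(X)=1$.*

*Proof.* A sequence with $h_\nu/d_\nu^{1/k}\to\infty$ would contradict Theorem 4.1(2). If $h^{p,p}(X)=1$, then every nonzero closed semipositive $\Omega$ is cohomologous to $c\,\omega^p$ with $c>0$. Hence $\int_X\Omega^k\wedge\omega^{n-kp}>0$. ∎

**Remark 4.3.** (1) The exponent in Theorem 4.1(1) is optimal. Take $X=R^n$ and $X_\nu=R_\nu^n$, where $R_\nu\to R$ are étale Galois coverings of a curve of genus at least two, with degrees tending to infinity. Then $h_\nu\asymp d_\nu^{p/n}$. By the Künneth formula, $\Omega$ is a positive multiple of $(\sum_j\operatorname{pr}_j^*\beta)^p$ for a nonzero semipositive $(1,1)$-form $\beta$ on $R$. So its capacity is positive somewhere.

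(2) Prasad and Yeung [PY] constructed four-dimensional compact ball quotients with the Betti numbers of $\mathbb P^4$. For these, Corollary 4.2 gives $h^{2,0}(X')=O(d^{1/2})$ on all étale Galois coverings, whether or not they are congruence coverings.

## 5. Proof of the results related to the Sarnak–Xue conjecture

We work in Setting 1.1, with a $G$-invariant Kähler form $\omega$ on $\mathcal D$. Fix the following data:

- a finite-dimensional complex representation $(\rho,F)$ of $G$;
- a $G$-invariant Hermitian form $Q$ on $F$, possibly indefinite;
- a $K$-stable subspace $E\subset F$ on which $Q$ is positive definite.

Let $\sigma:\Gamma(\mathfrak n)\to U(r)$ be a unitary representation. Extend $Q$ to $F\otimes\mathbb C^r$ using the standard form on $\mathbb C^r$. Let $\mathcal H^p(\mathfrak n,\sigma)$ be the space of closed $(p,0)$-forms $u$ on $\mathcal D$ with values in $F\otimes\mathbb C^r$ such that

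- $\gamma^*u=(\rho(\gamma)\otimes\sigma(\gamma))u$ for all $\gamma\in\Gamma(\mathfrak n)$;
- at each point $g\cdot o$, the form $u$ takes values in $\rho(g)E\otimes\mathbb C^r$.

These forms are holomorphic. Write $u=\sum_\alpha u_\alpha\otimes e_\alpha$ in a basis of $F\otimes\mathbb C^r$, and put
$$\Omega_u=i^{p^2}\sum_{\alpha,\beta}Q(e_\alpha,e_\beta)\,u_\alpha\wedge\overline{u_\beta},\qquad |u|^2=\operatorname{tr}\Omega_u.$$
The form $\Omega_u$ is closed and $\Gamma(\mathfrak n)$-invariant. It is semipositive because $Q$ is positive definite on $\rho(g)E\otimes\mathbb C^r$.

When $F=E=\mathbb C$, the space $\mathcal H^p(\mathfrak n,\sigma)$ consists of all holomorphic $p$-forms on $X(\mathfrak n)$ with values in the flat bundle defined by $\sigma$, since these are closed by Hodge theory. So the next result contains Theorem 1.5.

**Theorem 5.1.** *There is a constant $C$, independent of $\mathfrak n$, $r$ and $\sigma$, such that*
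$$\sup|u|^2\le C\,V(\mathfrak n)^{p/n}\,\mathbb E(|u|^2)\qquad\text{for all }u\in\mathcal H^p(\mathfrak n,\sigma),$$
*and*
$$\dim\mathcal H^p(\mathfrak n,\sigma)\le C\,r\,V(\mathfrak n)^{p/n}.$$

*Proof.* We add finitely many translates of $\Omega_u$ to obtain a form whose capacity is bounded below on a fixed ball. The sum lives on a covering of $X(\mathfrak n)$ of bounded degree, where we apply Theorem 3.1. In Steps 1–3 we normalize $\sup|u|=1$.

**Step 1 (Uniform continuity).** For $g\in G$, put $u^g=\rho(g)^{-1}g^*u$. This holomorphic form takes values in $\rho(h)E\otimes\mathbb C^r$ at $h\cdot o$. It satisfies $\Omega_{u^g}=g^*\Omega_u$ and $|u^g|\le1$.

Fix a Hermitian inner product on $F$. For $h$ in a compact subset of $G$, the resulting norm on $\rho(h)E\otimes\mathbb C^r$ is comparable to the $Q$-norm, uniformly in $h$ and $r$. By Cauchy's estimates, the forms $g^*\Omega_u$ are therefore bounded in $C^1$ near $o$, uniformly in $g$, $u$, $\mathfrak n$ and $\sigma$.

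Put $P_u(g)=(g^*\Omega_u)_o$, a semipositive form at $o$. Since $P_u(gh)=(h^*g^*\Omega_u)_o$, we obtain
$$P_u(gh)-P_u(g)\to0\quad\text{as }h\to1,\quad\text{uniformly in }g,u,\mathfrak n,\sigma. \tag{5.1}$$
Also, $P_u(g\kappa)=\kappa^*P_u(g)$ for $\kappa\in K$.

**Step 2 (The choice of translates).** Since $\mathcal D$ is irreducible, $K$ acts irreducibly on the holomorphic cotangent space at $o$. Lemma 2.3 gives $\kappa_1,\dots,\kappa_m\in K$ such that every member of the compact set
$$\mathcal K=\Big\{\sum_j\kappa_j^*P:\ P\text{ semipositive at }o,\ \operatorname{tr}P=1\Big\}$$
has positive capacity. Let $\eta$ and $c$ be the constants of Lemma 2.2 for $\mathcal K$.

By (5.1), there is an open neighbourhood $U$ of $1\in G$ such that
$$\|P_u(gh)-P_u(g)\|\le\eta/m\qquad(g\in G,\ h\in U\cdot U) \tag{5.2}$$
for all normalized $u$.

Choose a ball $B\subset U\cdot o$ centred at $o$, so small that any $\gamma\in\Gamma$ with $\gamma B\cap B\ne\emptyset$ fixes $o$. Then $B$ embeds in the quotient of $\mathcal D$ by any torsion-free subgroup of $\Gamma$.

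Finally, choose a compact set $Z\subset G$ with $\Gamma Z=G$. Since $\mathbf G(\Bbbk)$ is dense and $ZK$ is compact, there is a finite set $S\subset\mathbf G(\Bbbk)$ such that
$$S\cap yU\ne\emptyset\qquad\text{for every }y\in ZK. \tag{5.3}$$
None of these choices depends on $\mathfrak n$, $\sigma$ or $u$.

**Step 3 (The sup-norm bound).** The function $|u|$ attains its maximum at a point $\delta g\cdot o$ with $\delta\in\Gamma$ and $g\in Z$. Thus $\operatorname{tr}P_u(\delta g)=1$. Define
$$\Theta=\sum_{\gamma\in S}(\delta\gamma)^*\Omega_u,\qquad \Lambda=\Gamma(\mathfrak n)\cap\bigcap_{\gamma\in S}\gamma^{-1}\Gamma(\mathfrak n)\gamma,\qquad Y=\Lambda\backslash\mathcal D.$$

Since $\Gamma(\mathfrak n)$ is normal in $\Gamma$, we have $(\delta\gamma)\Lambda(\delta\gamma)^{-1}\subset\Gamma(\mathfrak n)$ for every $\gamma\in S$. So each $\delta\gamma$ induces a finite, holomorphic, locally isometric covering $Y\to X(\mathfrak n)$. It follows that $\Theta$ is a closed semipositive form on $Y$, with
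$$\mathbb E_Y(\operatorname{tr}\Theta)=\#S\cdot\mathbb E_{X(\mathfrak n)}(|u|^2). \tag{5.4}$$
Lemma 2.4 bounds $[\Gamma(\mathfrak n):\Lambda]$ independently of $\mathfrak n$, so
$$\operatorname{vol}Y\le C\,V(\mathfrak n). \tag{5.5}$$

By (5.3), we can choose $\gamma_j\in S\cap g\kappa_jU$ for each $j$. For $h\in U$, inequality (5.2) gives
$$\Big\|\sum_jP_u(\delta\gamma_jh)-\sum_j\kappa_j^*P_u(\delta g)\Big\|\le\eta.$$
The second sum belongs to $\mathcal K$, so the first has capacity at least $c$.

Each element of $S$ occurs at most $m$ times among the $\gamma_j$. Hence, in the order of semipositive forms,
$$(h^*\Theta)_o=\sum_{\gamma\in S}P_u(\delta\gamma h)\ \ge\ \frac1m\sum_jP_u(\delta\gamma_jh).$$
Since $h$ is a holomorphic isometry, this shows that $\operatorname{cap}\Theta\ge c/m$ on $B$.

Now apply Theorem 3.1 on $Y$. Together with (5.4), it gives
$$\frac cm\Big(\frac{\operatorname{vol}B}{\operatorname{vol}Y}\Big)^{p/n}\le\#S\cdot\mathbb E(|u|^2).$$
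By (5.5), we conclude that $1\le C\,V(\mathfrak n)^{p/n}\,\mathbb E(|u|^2)$. This is the first assertion.

**Step 4 (The dimension bound).** Let $u_1,\dots,u_t\in\mathcal H^p(\mathfrak n,\sigma)$ be orthonormal for the norm $\mathbb E(|u|^2)^{1/2}$. Evaluation at a point $x$ has rank at most $\binom np r\dim E$. By Step 3, the square of its operator norm is at most $C\,V(\mathfrak n)^{p/n}$. Therefore
$$\sum_{a=1}^t|u_a(x)|^2\le\binom np\,r\dim E\cdot C\,V(\mathfrak n)^{p/n}.$$
The mean of the left-hand side is $t$. This proves the second assertion. ∎

**Corollary 5.2.** *In Setting 1.1, let $\pi$ be an irreducible unitary representation of $G$. Suppose that $H^{p,0}(\mathfrak g,K;\pi\otimes F)$ or $H^{0,p}(\mathfrak g,K;\pi\otimes F)$ is nonzero for some irreducible finite-dimensional representation $(\rho,F)$. Then $m(\pi,\mathfrak n)=O(V(\mathfrak n)^{p/n})$.*

*Proof.* Complex conjugation preserves multiplicities and exchanges the two cases, so we treat type $(p,0)$. Write $\mathfrak g_{\mathbb C}=\mathfrak k_{\mathbb C}\oplus\mathfrak p^+\oplus\mathfrak p^-$, where $\mathfrak p^+$ is the holomorphic tangent space at $o$. Let $H_\pi$ be the space of $K$-finite vectors of $\pi$.

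For unitary $\pi$ with nonzero cohomology, the differential of the complex $C^*(\mathfrak g,K;H_\pi\otimes F)$ vanishes [BW, II, Proposition 3.1]. Decompose $F$ into eigenspaces for the centre of $K$. For one such eigenspace $E$, there is a nonzero element
$$\varphi\in\operatorname{Hom}_K(\Lambda^p\mathfrak p^+,H_\pi\otimes E),$$
and it is a cocycle.

We next construct $Q$. The Cartan involution $\theta$ is conjugation by an element $z$ of the centre of $K$. Choose an inner product on $F$ with $\rho(g)^*=\rho(\theta g)^{-1}$. Let $\lambda$ be the eigenvalue of $\rho(z)$ on $E$, and put $J=\lambda^{-1}\rho(z)$. Since $z^2$ is central in $G$, the operator $J^2$ is scalar. It equals $1$ on $E$, so $J$ is a unitary involution. The relation $J\rho(g)=\rho(\theta g)J$ shows that the Hermitian form $Q(v,w)=\langle Jv,w\rangle$ is $G$-invariant. It is positive definite on $E$.

The map $u\mapsto\big(g\mapsto\rho(g)^{-1}(g^*u)_o\big)$ identifies the de Rham complex of $\Gamma(\mathfrak n)$-equivariant $F$-valued forms on $\mathcal D$ with
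$$C^*\big(\mathfrak g,K;C^\infty(\Gamma(\mathfrak n)\backslash G)\otimes F\big)$$
[BW, VII, §2]. For every $G$-map $j:\pi\to L^2(\Gamma(\mathfrak n)\backslash G)$, the cocycle $(j\otimes1)\circ\varphi$ thus defines an element of $\mathcal H^p(\mathfrak n,1)$. This assignment is linear. It is injective, because every nonzero $j$ is injective. Hence $m(\pi,\mathfrak n)\le\dim\mathcal H^p(\mathfrak n,1)$, and Theorem 5.1 applies. ∎

**Corollary 5.3.** *If $G=SU(n,1)$ and $\pi$ is as in Corollary 5.2, then $m(\pi,\mathfrak n)=O(V(\mathfrak n)^{2/s(\pi)})$. In particular, Conjecture 1.2 holds for $\pi$.*

*Proof.* By Corollary 5.2, it suffices to check the standard inequality $s(\pi)\le2n/p$.

By the classification of Vogan and Zuckerman [VZ], $\pi$ is a module $A_{\mathfrak q}(\lambda)$. For $SU(n,1)$, such a module has cohomology in the bidegrees $(a+j,b+j)$ with $0\le j\le n-a-b$. When $a+b<n$, the noncompact simple factor of its Levi subgroup $L$ is $SU(n-a-b,1)$. In our case $ab=0$ and $a+b=p$. If $p=n$, then $\pi$ belongs to the discrete series and $s(\pi)=2$.

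Suppose $p<n$. Let $\alpha$ be the short positive restricted root. The half-sums of the positive restricted roots of $G$ and $L$ are $n\alpha$ and $(n-p)\alpha$. The Langlands parameter of $A_{\mathfrak q}(\lambda)$ has continuous part equal to the half-sum for $L$ [VZ, Theorem 6.16].

Parametrize the split torus by $a_t$, with $\alpha(\log a_t)=t$. The standard estimate for matrix coefficients of induced representations [K, Chapter VII] shows that the $K$-finite matrix coefficients of $\pi$ on $Ka_tK$ are
$$O\big((1+t)^C e^{(n-p)t-nt}\big)=O\big((1+t)^Ce^{-pt}\big)\qquad(t\ge0).$$
The Haar density in these coordinates is $O(e^{2nt})$. So the coefficients lie in $L^s(G)$ for every $s>2n/p$, as required. ∎
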